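\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[mathscr]{eucal}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\surf}{\mathfrak{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Weyl}{\mathscr{W}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\m}{\mathfrak{m}}

\title[Symmetries of Fock-Goncharov spaces]{The symmetries of Fock-Goncharov spaces\\ come from the surface}
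\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We compute the cluster modular group of the Fock-Goncharov space of framed $\mathrm{PGL}_n$-local systems, for every $n\geq 3$ and every surface of genus at least two with at least two punctures. It is generated by mapping classes, the Weyl groups at the punctures, and duality. This is also the group of cluster symmetries of the Fock-Goncharov quantum space. The proof recovers Thurston's measured laminations from the mutation class of the quiver, by comparing snake matrices with generic modules over a Jacobian algebra.
\end{abstract}
\maketitle

For a punctured surface $\surf$ and an integer $n\geq 2$, the $\mathrm{SL}_n(\CC)$-character variety of $\surf$ has two well-known quantizations. The skein algebra is made of knots and webs in the thickened surface, so its topological meaning is evident. The Fock-Goncharov quantum space $\mathscr{T}^q_n(\surf)$ is made of quantum tori \cite{FG06,FG09a}. One attaches a quiver to an ideal triangulation, mutates it in all possible ways, and glues one torus for each resulting quiver. At $q=1$ these tori form an atlas on the moduli space $\X_n(\surf)$ of framed $\mathrm{PGL}_n(\CC)$-local systems.

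The quantum trace map leads from the first quantization to the second. It was constructed for $n=2$ by Bonahon-Wong \cite{BW}. For general $n$, Douglas \cite{Dou} showed that the quantized snake matrices, its local building blocks, are points of quantum $\mathrm{SL}_n$; see also \cite{CS}. The map itself was obtained by Kim \cite{Kim} for $n=3$ and by L\^e-Yu \cite{LY} in general. For recent developments, see \cite{HW,CHW,SS}.

All of this work passes from the surface to the quiver. We are interested in the opposite direction: how much of the surface does the Fock-Goncharov space remember? When $n=2$, its charts correspond to tagged triangulations \cite{FST}. When $n\geq3$, apart from a few small cases, the atlas involves infinitely many non-isomorphic quivers, most of which have no known topological meaning. The initial quiver might reappear among them for a reason unrelated to $\surf$.

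Such reappearances are recorded by the \textit{cluster modular group} $\Gamma_n(\surf)$. It consists of the transformations of $\X_n(\surf)$ given by sequences of mutations that return to the initial quiver. For generic $q$, a sequence acts trivially on $\mathscr{T}_n^q(\surf)$ exactly when it acts trivially on $\X_n(\surf)$ \cite{FG09b,KN}, so this is equally the group of cluster symmetries of the quantum space. Fock-Goncharov \cite{FG06} showed that it contains the mapping class group. Goncharov-Shen \cite{GS18} showed that it also contains a copy of the symmetric group $S_n$ for each puncture, and the involution dualizing a local system. We prove that there is nothing else.

\begin{theorem*}
Let $n\geq 3$, and let $\surf$ have genus $g\geq 2$ and $s\geq 2$ punctures. Then
\begin{equation*}
\Gamma_n(\surf)\;\cong\;\big(\MCG(\surf)\ltimes (S_n)^s\big)\times \ZZ/2 .
\end{equation*}
Moreover, the space of measured laminations and the curve complex of $\surf$ can be described in terms of the mutation class of the quiver alone.
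\end{theorem*}

See Theorems \ref{thm:main} and \ref{thm:lam}. For $n=2$ the cluster modular group is known; see \cite{ASS,BS}. For the analogous problem for Grassmannians, and for higher rank examples of finite mutation type, see \cite{Fra,FP}. To our knowledge, for $n\geq3$ the group had not been computed for any surface of positive genus. Some restriction on $\surf$ is necessary: for $n=3$ the thrice-punctured sphere has type $E_6^{(1,1)}$, whose cluster modular group is infinite. We do not treat genus zero, genus one, or a single puncture.

Our proof uses the quivers with potentials of Derksen-Weyman-Zelevinsky \cite{DWZ1,DWZ2}. The potentials that we use are variants of those of Labardini-Fragoso \cite{Lab}, Goncharov \cite{Gon}, Abrikosov \cite{Abr}, and Smith \cite{Smi}. Our analysis of them extends arguments given for $n=2$ in \cite{Lad,GLS}. It is guided by the idea, found in \cite{Chr}, that each edge of a triangulation carries a preprojective algebra. The reduction to the curve complex follows Ivanov \cite{Iva}, as does the work of March\'e-Simon \cite{MS} on $\mathrm{SL}_2$-character varieties. The last step adapts an argument of Bridgeman-Canary-Labourie \cite{BCL}.

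\section{Fock-Goncharov quivers}

Throughout, $n\geq3$, and $\surf$ is obtained from a closed oriented surface $\widehat\surf$ of genus $g\geq2$ by removing $s\geq2$ punctures. A \textit{curve} is an isotopy class of essential, non-peripheral simple closed curves. Elements of $\MCG(\surf)$ preserve the orientation and may permute the punctures. We write $\X=\X_n(\surf)$, $\Gamma=\Gamma_n(\surf)$, and $[x]_+=\max(x,0)$.

\subsection{The quiver of a triangulation}

\subsubsection{A preferred triangulation}\label{sss:triang}
Take $2g-1$ squares. Glue the right side of square $i$ to the left side of square $h(i)$, and its top to the bottom of square $h'(i)$, where
\[
h=(2\;3)(4\;5)\cdots(2g-2\;\;2g-1),\qquad h'=(1\;2)(3\;4)\cdots(2g-3\;\;2g-2).
\]
The commutator $(hh')^2$ is a single cycle, so the result has one vertex and genus $g$. Replace square $1$ by a vertical stack of $s$ squares, each with its left side glued to its right side. Cutting all squares along parallel diagonals gives an ideal triangulation $\lambda$ of $\surf$, which we now fix. Every puncture has valence at least $6$, and no triangle has two sides identified.

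The lowest square of the stack and the square $2g-1$ are annuli $\mathbb A_1$ and $\mathbb A_2$, each made of two triangles. Their cores $\gamma_1,\gamma_2$ are disjoint, and $\surf-(\gamma_1\cup\gamma_2)$ is connected. The two boundary circles of $\mathbb A_1$ pass through different punctures.

\subsubsection{Vertices and arrows}
Place a copy of the discrete triangle
\[
\Theta_n=\{\nu=(\nu_1,\nu_2,\nu_3)\in\ZZ_{\geq0}^3;\ \nu_1+\nu_2+\nu_3=n\}
\]
in each triangle of $\lambda$, numbering the corners clockwise. We think of $\nu$ as $n$ \textit{tokens} distributed among the corners. The \textit{move} $m_i$ takes one token from corner $i+1$ to corner $i+2$, with indices modulo $3$.

The vertex set $I$ of the \textit{Fock-Goncharov quiver} $Q$ consists of the non-corner points of the discrete triangles, identified along the edges of $\lambda$. There is an arrow $\nu\to m_i\nu$ whenever $\nu_i,\nu_{i+1}\geq1$. We say that it \textit{circles} corner $i$, and call it a \textit{corner arrow} if $\nu_i=n-1$. Up to reversing all arrows, $Q$ is glued from the quivers of \cite[\S2]{Dou}. Put $\varepsilon_{vu}=\#\{v\to u\}-\#\{u\to v\}$.

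\subsubsection{Faces and straight cycles}
The small downward-facing triangles of the discrete triangles are oriented cycles of $Q$, called \textit{positive faces}. There are two kinds of \textit{negative faces}: the upward-facing triangles with no side on an edge of $\lambda$, and the quadrilaterals formed by two upward-facing triangles that share a segment of an edge not ending at a puncture. Each arrow lies on one positive face and, unless it is a corner arrow, on one negative face.

If $v,v'\in I$ are neighbors on an edge, half of a quadrilateral face is a path of length two from $v$ to $v'$. We call it an \textit{edge step}. An \textit{edge word} is a possibly empty product of edge steps.

For a puncture $p$ and $1\leq k\leq n-1$, the arrows circling a corner at $p$ that holds $k$ tokens form an oriented cycle $C_{p,k}$, called a \textit{straight cycle}. Each arrow occurs exactly once in exactly one straight cycle. A path is \textit{straight} if it follows a straight cycle. Let $\delta_{p,k}\in\ZZ^I$ count the visits of $C_{p,k}$ to each vertex.

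\subsection{Tropical points}

\subsubsection{Mutations}
The space $\X$ has Fock-Goncharov coordinates $X_v$, $v\in I$. Mutation at $k$ changes the quiver in the usual way, and the coordinates by
\[
X_k'=X_k^{-1},\qquad X_v'=X_vX_k^{[\varepsilon_{vk}]_+}(1+X_k)^{-\varepsilon_{vk}}\quad(v\neq k).
\]
A \textit{seed} is a quiver with coordinates obtained by iterated mutation. The group $\Gamma$ consists of the birational automorphisms of $\X$ given by a sequence of mutations followed by an isomorphism of the resulting quiver with $Q$.

There are two kinds of tropical points, each given by a vector in $\RR^I$ for every seed. An \textit{$\mathcal X$-point} $y$ and an \textit{$\mathcal A$-point} $a$ mutate by
\[
y_k'=-y_k,\quad y'_v=y_v+[\varepsilon_{vk}]_+y_k-\varepsilon_{vk}[y_k]_+,\qquad
a_k'=-a_k+\max\Big(\sum_{k\to u}a_u,\sum_{u\to k}a_u\Big),\quad a_v'=a_v .
\]
The group $\Gamma$ acts on both kinds, and $a\mapsto y=\varepsilon a$ commutes with mutation. We call $y$ \textit{unweighted} if it lies in the image of $\varepsilon$. On this image, the linear pieces of a mutation preserve the skew form $\omega(\varepsilon a,\varepsilon a')=a\cdot\varepsilon a'$. See \cite{FG09a}. Unless another seed is mentioned, we use the seed of $\lambda$.

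\begin{definition}
Two $\mathcal X$-points $y,y'$ are \textit{coherent} if $y_vy'_v\geq0$ for every vertex $v$ of every seed.
\end{definition}

Coherence is a closed, $\Gamma$-invariant relation. A nonnegative linear combination of pairwise coherent points does not depend on the seed in which it is formed.

\subsubsection{Hives}
Extend $a\in\RR^I$ by zero at the corners. Each arrow $b$ is the short diagonal of a rhombus made of two small triangles. Let $r_b(a)$ be the sum of the values of $a$ at the ends of $b$, minus the sum at the other two vertices of the rhombus. Following \cite{KT,GS15}, call $a$ a \textit{hive} if all $r_b(a)\geq0$.

The following identities are read off from the definition. If a straight cycle enters $v$ by $b$ and leaves by $b'$, then
\begin{equation}\label{eq:flow}
(\varepsilon a)_v=r_{b'}(a)-r_b(a).
\end{equation}
If $v_0,\dots,v_n$ are the points of an edge, and $b,b'$ are the two arrows at $v_k$ in one of the adjacent triangles, then
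\begin{equation}\label{eq:concave}
2a_{v_k}-a_{v_{k-1}}-a_{v_{k+1}}=r_b(a)+r_{b'}(a).
\end{equation}

Adding $\delta_{p,k}$ to $a$ raises $r_b$ by $2$ on $C_{p,k}$, lowers it by $1$ on $C_{p,k\pm1}$, and changes no other $r_b$. In particular $\varepsilon\delta_{p,k}=0$. Call $a$ \textit{normalized} if the minimum of $r_b(a)$ on each straight cycle is $0$. Since the Cartan matrix is invertible, every unweighted $y$ has a normalized lift $a$.

\subsubsection{Geometric symmetries}
The group $\Weyl=(S_n)^s$ acts birationally on $\X$ by reordering the eigenlines at the punctures. Let $w_0\in\Weyl$ be its longest element, and let $*$ be the duality involution of $\X$.

\begin{theorem}[Fock-Goncharov, Goncharov-Shen]\label{thm:GS}
The groups $\MCG(\surf)$ and $\Weyl$ and the involution $*$ lie in $\Gamma$. The involution $\DT=*\circ w_0$ is the cluster Donaldson-Thomas transformation, and is central in $\Gamma$. On $\mathcal A$-points:
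\begin{enumerate}
\item the simple reflections of $\Weyl$ act by $a\mapsto a-\big(\min_{b\in C_{p,k}}r_b(a)\big)\delta_{p,k}$;
\item the involution $*$ acts triangle by triangle, and $(*a)_{v_k}=a_{v_{n-k}}$ on each edge;
\item if $a(\nu)=\sum_if_i(\nu_i)$ on a triangle, where $f_i(0)=f_i(n)=0$, then $(*a)(\nu)=\sum_if_i(n-\nu_i)$ on that triangle.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{FG06} and \cite{GS18}. Item (1) is the tropicalization of the action by partial potentials. Item (3) expresses that duality is equivariant under rescaling the decorations of the three flags.
\end{proof}

Write $\bar a=\DT(a)$ and $\bar y=\DT(y)$. The normalized points are exactly those fixed by $\Weyl$. So if $a$ is normalized, then $\bar a=*a$, and $\bar a$ is normalized too.

\subsection{Snake matrices and laminations}

\subsubsection{Snake matrices}
The monodromy along an oriented curve $\gamma$, in minimal position with respect to $\lambda$, is a product of edge matrices and of left and right matrices; see \cite[\S9]{FG06} and \cite[\S1]{Dou}. We use positive $n$-th roots of positive coordinates, and denote the trace by $\Tr_\gamma$. The product
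\[
h_\gamma=\Tr_\gamma\,\Tr_{\gamma^{-1}}
\]
is a rational function on $\X$.

Suppose that an oriented arc crosses a corner of a triangle. The \textit{level} $\ell(v)$ of a point $v\in\Theta_n$ is the number of tokens to the left of the arc. Let $V$ be the set of points with $1\leq\ell(v)\leq n-1$. Call $N\subseteq V$ \textit{closed} if every move from $N$ to $V-N$ lowers the level.

\begin{lemma}\label{lem:snake}
The $(i,j)$-entry of the product of the entry edge matrix, the left or right matrix, and the exit edge matrix is
\[
\prod_{v\in V}X_v^{-\ell(v)/n}\ \sum_N\ \prod_{v\in N}X_v .
\]
Here $N$ runs over the closed sets that meet the entry side in the levels $\geq i$ and the exit side in the levels $\geq j$.
\end{lemma}

\begin{proof}
The snake factorization consists of elementary matrices and of one matrix $X_v^{-\ell(v)/n}\mathrm{diag}(X_v,\dots,X_v,1,\dots,1)$ for each $v\in V$, in which $X_v$ is repeated $\ell(v)$ times. Consider a left turn from the side $\nu_2=0$ to the side $\nu_3=0$, so that $\ell=\nu_1$. The elementary matrices are $U_k=1+e_{k,k+1}$. The $l$-th occurrence of $U_k$ stands between the diagonal matrices of $(k,l-1,\cdot)$ and $(k,l,\cdot)$. It precedes the $l$-th occurrence of $U_{k+1}$, which precedes the $(l+1)$-th occurrence of $U_k$.

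A term of the product is a choice of occurrences at which the row index rises. It contains $X_v$ exactly when the row index at the matrix of $v$ is at most $\ell(v)$. So it contains an initial segment of each level. The only constraint is that $(k+1,l,\cdot)$, if it lies in $V$, is present whenever $(k,l,\cdot)$ is. These are the closed sets. For a right turn the row index falls, and the same argument applies with final segments.
\end{proof}

\subsubsection{Laminations}\label{sss:lam}
Let $\ML$ be the space of compactly supported measured laminations on $\surf$, and let $i(\cdot,\cdot)$ be the intersection number. For $\mu\in\ML$, define $d(\mu)\in\RR^I$ to be $i(\mu,e)$ at the vertices of an edge $e$, and half the sum of these numbers over the three sides at the interior vertices of a triangle. Put
\[
\iota(\mu)=\varepsilon\, d(\mu).
\]
This vector equals Thurston's shear coordinate of $\mu$ at the two extreme vertices $v_1,v_{n-1}$ of each edge, and vanishes elsewhere. So $\iota$ is a homeomorphism from $\ML$ onto a linear subspace of $\RR^I$, whose rational points are the rationally weighted multicurves. It pulls $\omega$ back to a nonzero multiple of Thurston's symplectic form. For these facts, see \cite{PH,FG07}. We also use that weighted nonseparating curves are dense in the space of measured laminations of any surface of positive genus.

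By Lemma \ref{lem:snake}, the exponents occurring in $\Tr_\gamma$ have a largest and a smallest element, obtained by taking $N=V$ or $N=\emptyset$ at every crossing. They differ by $d(\gamma)$. Hence the largest and smallest exponents of $h_\gamma$ differ by $2d(\gamma)$.

\section{Generic modules}

\subsection{Invariants of integral tropical points}

Paths are composed from left to right, and $\m$ is the arrow ideal of the completed path algebra. A \textit{potential} $W$ is a possibly infinite linear combination of cycles, taken up to rotation. Its \textit{Jacobian algebra} $J$ is the quotient by the closed ideal generated by the cyclic derivatives $\partial_bW$. Two potentials are \textit{right equivalent} if they differ by an automorphism fixing the vertices. A property holds for a \textit{very general} potential if it holds outside countably many hypersurfaces, each involving finitely many coefficients. A very general potential is \textit{nondegenerate}, meaning that it can be mutated indefinitely without creating $2$-cycles \cite[\S7]{DWZ1}.

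A module is a representation of the quiver satisfying the relations of $J$. Let $S_v$ be the simple module at $v$, and let $P_v$ be the projective module spanned by the paths starting at $v$. A path from $u$ to $u'$ defines a map $P_{u'}\to P_u$. A \textit{brick} is a module whose endomorphism algebra is $\CC$.

Fix any seed and a very general potential on its quiver. For $y\in\ZZ^I$, let $M_y$ be the cokernel of a general map
\[
f:\ P^-=\bigoplus_vP_v^{[-y_v]_+}\longrightarrow P^+=\bigoplus_vP_v^{[y_v]_+}.
\]
Let $d(y)$ be its dimension vector. Let $F_y=\sum_{c}\chi(\mathrm{Gr}_c(M_y))X^c$, where $\mathrm{Gr}_c$ is the variety of submodules of dimension vector $c$. For a module $M'$, put
\[
\E(M_y,M')=\dim\mathrm{coker}\,\Hom(f,M')=\dim\Hom(M_y,M')-y\cdot\underline{\dim}\,M'.
\]
Finally, put $\E(y)=\E(M_y,M_y)$, using the same module twice, and $\E(y,y')=\E(M_y,M_{y'})+\E(M_{y'},M_y)$, using independent general choices.

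\begin{proposition}\label{prop:generic}
The algebra $J$ is finite-dimensional, and the data above do not depend on the very general potential. Moreover, the following hold in every seed.
\begin{enumerate}
\item The numbers $\E(y)$ and $\E(y,y')$ are unchanged by mutation, hence are $\Gamma$-invariant. If $\E(y,y')=0$, then $y$ and $y'$ are coherent.
\item If $y=\varepsilon a$, then $d(y)=a+\bar a$, and the function $\Phi_a=X^{-\bar a}F_y$ of positive coordinates is unchanged by mutation.
\item Let $y$ be unweighted. If $y_v>0$, then $S_v$ is a quotient of $M_y$. If $\bar y_v<0$, then $S_v$ is a submodule of $M_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
This collects known results. First fix any nondegenerate potential. Since $\DT$ is a cluster transformation and an involution, the injective hull $I_v$ of $S_v$ is the module of the cluster variable $\DT^*(A_v)$; see \cite{Kel,DWZ2}. Here $A_v$ is the initial cluster variable at $v$. So $J$ has a finite dimension, independent of the potential. Also $A_v\,\DT^*(A_v)$ is the $F$-polynomial of $I_v$ evaluated at $X_u=\prod_{u'}A_{u'}^{\varepsilon_{uu'}}$. If $R$ is the module of a cluster variable, then $\dim\Hom(M_y,R)$ is the tropicalization at $y$ of the $F$-polynomial of $R$ \cite{Fei}. Taking $R=I_v$ gives $d(y)_v=a_v+\bar a_v$.

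Mutation of decorated representations takes the general presentation of weight $y$ to the general presentation of the mutated weight \cite{Pla}. It preserves the symmetrized $E$-invariant \cite[Theorem 7.1]{DWZ2}. By \cite[Lemma 5.2]{DWZ2}, mutation at $k$ multiplies $F_y$ by $(1+X_k)^{\bar y_k}X_k^{-[\bar y_k]_+}$. The mutation formulas multiply $X^{\bar a}$ by the same factor. Here we used that the injective weight of $M_y$ is $y-\varepsilon d(y)=-\bar y$. This weight is a lower bound for the dimension vector of the socle, which gives the second half of (3).

The entries of $f$ lie in $\m$, which gives the first half of (3) for any $y$. It also shows that $\Hom(f,M_{y'})$ is not onto if $y_v<0<y'_v$. So $\E(y,y')=0$ implies coherence.

It remains to vary the potential. For fixed $y,y'$, our data are constructible functions of finitely many of its coefficients, invariant under right equivalence. They are therefore constant on a dense open invariant set. Near a nondegenerate potential, the coefficients of the mutated potential can be chosen to be regular functions \cite[\S\S4, 7]{DWZ1}. Since mutation is an involution, some nondegenerate potential lies in this open set both before and after a given mutation.
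\end{proof}

In particular, for an unweighted integral point $y$, the function
\[
H_y=\Phi_a\Phi_{\bar a}=X^{-d(y)}F_yF_{\bar y}
\]
on $\X$ depends only on $y$, and $y\mapsto H_y$ is $\Gamma$-equivariant. Its largest and smallest exponents are $\pm d(y)$.

\subsection{Main result}

\begin{theorem}\label{thm:main}
The group $\Gamma$ is generated by $\MCG(\surf)$, $\Weyl$, and $*$. More precisely,
\[
\Gamma=\big(\MCG(\surf)\ltimes\Weyl\big)\times\langle\DT\rangle .
\]
\end{theorem}

\begin{theorem}\label{thm:lam}
Let $\mathscr B$ be the set of nonzero, unweighted, integral $\mathcal X$-points $y$ with $\E(y)\leq1$.
\begin{enumerate}
\item For $y\in\mathscr B$, the points $y$ and $\bar y$ are coherent.
\item The space $\iota(\ML)$ is the closure of the union of the rays through the points $y+\bar y$, for $y\in\mathscr B$.
\item Two weighted multicurves satisfy $i(\mu,\mu')=0$ if and only if $\iota(\mu)$ and $\iota(\mu')$ are coherent.
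\end{enumerate}
\end{theorem}

\begin{proof}[Sketch of proof (see {\upshape\S\ref{sec:proof}} for the details)]
A numerical argument shows that $M_y$ is a brick for $y\in\mathscr B$. We then put a very general potential in a normal form, and find that its Jacobian algebra has a nilpotent central element deforming the sum of the faces. A brick is killed by this element. This forces $d(y)$ to be constant along each edge, and the hive inequalities then force $y+\bar y$ to come from a multicurve. In the other direction, each nonseparating curve gives a point of $\mathscr B$, whose function $\Phi_a$ is the trace of the snake matrices.

Hence $\Gamma$ acts on the curve complex. By Ivanov's theorem, after composing with a mapping class, any element of $\Gamma$ fixes every lamination. It then fixes the functions $h_\gamma$, and these determine a very general local system up to duality.
\end{proof}

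\subsection{Example}\label{ss:example}

Let $\mathbb A$ be $\mathbb A_1$ or $\mathbb A_2$, and orient its core $\gamma$. It turns left in one triangle and right in the other, and it defines a level on the points of $\mathbb A$. Let $V\subseteq I$ be the set of vertices in the interior of $\mathbb A$, namely those of level $1,\dots,n-1$. Call an arrow in $V$ \textit{rising}, \textit{falling}, or \textit{horizontal} according to its effect on the level. We can name the two interior edges $e,e'$ so that the horizontal arrows run from $e$ to $e'$ in both triangles. Let $v\in e$, $v'\in e'$ be the vertices of level $1$, and $u\in e$, $u'\in e'$ those of level $n-1$. There are two horizontal paths $\sigma,\sigma'$ from $v$ to $v'$.

Let $a=1-\ell/n$ on $V$, and $a=0$ elsewhere. Then $r_b(a)=1$ on $\sigma$ and $\sigma'$, and $r_b(a)=0$ otherwise. So $a$ is normalized. By Theorem \ref{thm:GS}(3), $\bar a=\ell/n$ on $V$ and $\bar a=0$ elsewhere, which is the corresponding point for $\gamma^{-1}$. Writing $\mathbf 1$ for indicator vectors, Equation \eqref{eq:flow} and Proposition \ref{prop:generic} give
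\[
y=\varepsilon a=\mathbf 1_v-\mathbf 1_{v'},\qquad \bar y=\mathbf 1_u-\mathbf 1_{u'},\qquad d(y)=d(\bar y)=\mathbf 1_V=d(\gamma).
\]
We denote this point $y$ by $y_1$ or $y_2$, according to the annulus.

\section{Bricks and curves: proof of Theorems \ref{thm:main} and \ref{thm:lam}}\label{sec:proof}

\subsection{Surface potentials}

Let $W_0$ be the sum of the positive faces minus the sum of the negative faces. For complex parameters $w=(w_{p,k,l})$, put
\[
W_w=W_0+\sum_{p,k}\ \sum_{l\geq1}w_{p,k,l}\,C_{p,k}^{\,l},
\]
and let $J_w$ be its Jacobian algebra. The algebra $J_0$ is infinite-dimensional, but its relations are simple enough for direct computation.

\begin{proposition}\label{prop:potential} $ $
\begin{enumerate}
\item For every $N$, the potentials right equivalent modulo $\m^N$ to some $W_w$ are Zariski dense among all potentials modulo $\m^N$.
\item In $J_0$, a non-straight path ending on an edge of $\lambda$ is either zero or equal to a path ending in an edge step.
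\item There is an element $z_w\in\m$, with coefficients polynomial in $w$, that is central in $J_w$ for $w=0$ and for very general $w$. In $J_0$, each face based at a vertex $v$ equals the component of $z_0$ at $v$.
\end{enumerate}
\end{proposition}

See Appendix \ref{app:potential} for the proof. By (1), each nonempty open condition on potentials that is invariant under right equivalence holds for a nonempty open set of parameters $w$. So, in the seed of $\lambda$, we may and will compute $M_y$ over $J_w$ with $w$ very general.

\subsection{From bricks to multicurves}

\begin{lemma}\label{lem:brick}
If $y\in\mathscr B$, then $M_y$ is a brick in every seed, and $y,\bar y$ are coherent.
\end{lemma}

\begin{proof}
Since $\DT\in\Gamma$, also $\bar y\in\mathscr B$. Work in any seed and put $d=d(y)=d(\bar y)$, so that $\varepsilon d=y+\bar y$. If $d=0$, then both $y$ and $\bar y=-y$ have no positive entry, which is impossible. Hence
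\[
1\leq\dim\mathrm{End}(M_y)=\E(y)+y\cdot d\leq1+y\cdot d,
\]
and similarly for $\bar y$. But $(y+\bar y)\cdot d=\varepsilon d\cdot d=0$. So $y\cdot d=\bar y\cdot d=0$, and both modules are bricks.

Suppose $y_v>0>\bar y_v$. By Proposition \ref{prop:generic}(3), $M_y$ has a nonzero endomorphism factoring through $S_v$. So $M_y=S_v$ and $y\cdot d=y_v>0$, a contradiction. The case $\bar y_v>0>y_v$ is symmetric.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lem:edge}
Let $y$ be unweighted and integral, with normalized lift $a$. Suppose that $z_w$ kills $M_y$. Then on each edge, with points $v_0,\dots,v_n$,
\[
d(y)_{v_j}\leq a_{v_1}+a_{v_{n-1}}\qquad(1\leq j\leq n-1).
\]
\end{lemma}

\begin{proof}
Choose $N$ such that $\m^N=0$ in $J_w$ for very general $w$. The dimension at $v_j$ of the cokernel of $f:P^-\to P^+$ over $J_w/(\m^N,z_w)$ is upper semicontinuous in the pair $(w,f)$, and its generic value is $d(y)_{v_j}$. So it suffices to prove the bound for $w=0$ and one map $f_0$.

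\textit{The map $f_0$.} By \eqref{eq:flow} and normalization, the numbers $r_b=r_b(a)$ form a nonnegative integer flow on each straight cycle $C$. This flow vanishes on some arrow, and its divergence at each visit to a vertex $u$ is $y_u$. It is therefore the sum of a family $\Pi_C$ of nontrivial straight paths, of which $[y_u]_+$ start and $[-y_u]_+$ end at each visit to $u$. At each visit, number these paths by the copies of $P_u$ in $P^+$ or $P^-$. Each path then defines a map from one summand of $P^-$ to one summand of $P^+$. Let $f_0$ be the sum of all these maps, over all $C$. Let $M'$ be its cokernel over $J_0/(\m^N,z_0)$.

\textit{Generators along the edge.} Let $T_k$ be the quotient of $M'_{v_k}$ by the images of the edge steps ending at $v_k$. Let $b$ and $b'$ be the arrows entering and leaving $v_k$ in one adjacent triangle. They belong to the two different visits of straight cycles to $v_k$. We claim that
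\begin{equation}\label{eq:top}
\dim T_k\leq r_b+r_{b'} .
\end{equation}

Let $U$ be the span of the paths ending at $v_k$, modulo the non-straight ones. Paths act on $U$ by being prepended. Write $U(P^\pm)$ for the sum, over the summands $P_u$ of $P^\pm$, of the part of $U$ starting at $u$. By Proposition \ref{prop:potential}(2), $T_k$ is a quotient of the cokernel of $f_0:U(P^-)\to U(P^+)$. The straight paths ending in $b$ span an invariant subspace $U'$. The quotient $U''=U/U'$ has as a basis the straight paths, including the trivial one, that can be continued by $b'$.

Let $C$ be the straight cycle containing $b'$. A basis vector of $U''(P^+)$ amounts to a path $\pi\in\Pi_C$ together with a path $\tau$ along $C$ that begins where $\pi$ begins and stops just before $b'$. The image of $f_0$ is spanned by the pairs in which $\pi$ is an initial segment of $\tau$. One pair remains for each $\pi$ containing $b'$, so the cokernel on $U''$ has dimension $r_{b'}$. After removing the final arrow $b$, the same count gives dimension $r_b$ on $U'$. This proves \eqref{eq:top}.

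\textit{Conclusion.} Since $M'$ is nilpotent, $M'_{v_j}$ is spanned by the images of lifts of the $T_k$ under edge words. An edge word that backtracks contains a face, so it kills $M'$. This leaves one edge word from $v_k$ to $v_j$. By \eqref{eq:top} and \eqref{eq:concave},
\[
\dim M'_{v_j}\leq\sum_{k=1}^{n-1}\big(2a_{v_k}-a_{v_{k-1}}-a_{v_{k+1}}\big)=a_{v_1}+a_{v_{n-1}}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:multicurve}
If $y\in\mathscr B$, then $y+\bar y\in\iota(\ML)$.
\end{proposition}

\begin{proof}
Let $a$ be a normalized lift of $y$. We first show that, on each triangle,
\begin{equation}\label{eq:split}
a(\nu)=\sum_if_i(\nu_i),\qquad f_i(0)=f_i(n)=0,\qquad f_i\text{ affine on }\{1,\dots,n-1\}.
\end{equation}

Suppose $n=3$. Reversing the three sides exchanges the in-neighbors and out-neighbors of the central vertex $v$. So $\bar y_v=-y_v$, and $y_v=0$ by coherence. The functions \eqref{eq:split} form a six-dimensional space and satisfy $(\varepsilon a)_v=0$. As there are seven vertices, they are all the solutions.

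Suppose $n\geq4$. The element $z_w$ acts on the brick $M_y$ as a nilpotent endomorphism, hence as zero. On an edge we have $d(y)_{v_j}=a_{v_j}+a_{v_{n-j}}$. This sequence is symmetric, and concave by \eqref{eq:concave}. By Lemma \ref{lem:edge} it is therefore constant for $1\leq j\leq n-1$. Both summands being concave, $a$ is affine on $v_1,\dots,v_{n-1}$.

Now consider the increment of $a$ along a move $m_1$ between two interior vertices. Slide this segment to the side $\nu_1=0$. By the hive inequalities, the increment weakly increases if we keep $\nu_3$ fixed, and weakly decreases if we keep $\nu_2$ fixed. In both cases we arrive at a segment not touching a corner, and all such segments of the side have the same increment. So our segment has that increment too. The same holds for $m_2$ and $m_3$. The three increments add up to zero, because there is a small triangle with interior vertices. Hence, after subtracting an affine function, $a$ vanishes in the interior and is constant on each open side. This gives \eqref{eq:split}.

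By Theorem \ref{thm:GS}(3), on each triangle
\[
d(y)(\nu)=\sum_{i:\ \nu_i>0}\kappa_i,\qquad \kappa_i=f_i(1)+f_i(n-1).
\]
The number $\kappa_i$ equals $r_b(d(y))$ for the corner arrow $b$ at corner $i$, so it is a nonnegative integer. Draw $\kappa_i$ disjoint arcs around corner $i$. The arcs match along the edges, and form a multicurve $\mu$ together with some peripheral loops. A loop around $p$ contributes $\sum_k\delta_{p,k}\in\ker\varepsilon$ to $d(y)$. Therefore $y+\bar y=\varepsilon d(y)=\iota(\mu)$.
\end{proof}

\subsection{From curves to bricks}

\begin{proposition}\label{prop:curve}
For $j=1,2$, we have $y_j\in\mathscr B$ and $H_{y_j}=h_{\gamma_j}$.
\end{proposition}

\begin{proof}
Use the notation of \S\ref{ss:example}. For $c\in\CC^*$, define a representation $M(c)$ with dimension vector $\mathbf 1_V$ as follows. The falling arrows act by zero. The other arrows act by parallel transport in the rank one local system on $\mathbb A$ for which $\sigma'$ acts as $c$ times $\sigma$.

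This is a $J_w$-module. Indeed, a derivative of $C_{p,k}^{\,l}$ visits a vertex outside $V$, so it acts by zero. If $b$ is rising or horizontal, each term of $\partial_bW_0$ contains a falling arrow or leaves $V$. If $b$ is falling, then $\partial_bW_0$ is the difference of two homotopic paths in $V$ with no falling arrow. For any other arrow, the relation starts or ends outside $V$.

The module $M(c)$ is generated at $v$, and $\sigma,\sigma'$ are the only paths from $v$ to $v'$ acting nontrivially. So the cokernel of a general map $P_{v'}\to P_v$ surjects onto $M(c)$ for some $c$. As $d(y)=\mathbf 1_V$, we get $M_y=M(c)$. This is a brick and $y\cdot d(y)=0$, so $\E(y)=1$.

The submodules of $M(c)$ correspond to the subsets of $V$ that are closed in both triangles. Lemma \ref{lem:snake} now says that $\Tr_\gamma=X^{-\bar a}F_y=\Phi_a$. Reversing the orientation gives $\Tr_{\gamma^{-1}}=\Phi_{\bar a}$.
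\end{proof}

\begin{corollary}\label{cor:equivariant}
For every nonseparating curve $\gamma$, there is $y\in\mathscr B$ with $y+\bar y=\iota(\gamma)$. The map $\iota$ is $\MCG(\surf)$-equivariant.
\end{corollary}

\begin{proof}
Write $\gamma=\psi\gamma_1$ with $\psi\in\MCG(\surf)$, and put $y=\psi y_1$. Then $H_y=h_\gamma$. Comparing extreme exponents, as in \S\ref{sss:lam}, gives $d(y)=d(\gamma)$. So $\iota(\gamma)=y+\bar y$, and this equals $\psi(y_1+\bar y_1)=\psi\iota(\gamma_1)$ by coherence. Thus $\iota$ is equivariant on nonseparating curves, and by density on $\ML$.
\end{proof}

\subsection{Recognizing disjoint curves}

\begin{proof}[Proof of Theorem {\upshape\ref{thm:lam}}]
Part (1) is Lemma \ref{lem:brick}. Part (2) follows from Proposition \ref{prop:multicurve}, Corollary \ref{cor:equivariant}, and the density of weighted nonseparating curves. For part (3), we suppress $\iota$ from the notation.

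Let $y\in\{y_1,\bar y_1\}$ and $y'\in\{y_2,\bar y_2\}$. The vectors $y,d(y)$ are supported in the interior of $\mathbb A_1$, and $y',d(y')$ in the interior of $\mathbb A_2$. So $\E(y,y')=0$. Hence $\gamma_1$ and $\gamma_2$ are coherent. By equivariance, so are any two disjoint curves whose union has connected complement.

Let $\gamma$ be nonseparating. Since $\surf-\gamma$ has positive genus, any other curve disjoint from $\gamma$ is a limit of weighted nonseparating curves of $\surf-\gamma$. It is therefore coherent with $\gamma$. If $\gamma\neq\gamma'$ are disjoint and both separating, then one of them lies in a positive genus component of the complement of the other. Approximating it by nonseparating curves in that component shows that they are coherent. Since $\iota$ is additive on disjoint curves, disjoint weighted multicurves are coherent.

Conversely, let $\mu,\mu'$ be coherent, and define $\xi\in\ML$ by $\iota(\xi)=\iota(\mu)+\iota(\mu')$. Then $\iota(\psi\xi)=\iota(\psi\mu)+\iota(\psi\mu')$ for all $\psi\in\MCG(\surf)$. Take for $\psi$ the $k$-th power of the Dehn twist along a curve $\eta$, divide by $k$, and let $k\to\infty$. We obtain
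\[
i(\eta,\xi)=i(\eta,\mu)+i(\eta,\mu').
\]
By continuity this holds for all $\eta\in\ML$. The choice $\eta=\xi$ gives $i(\xi,\mu)=0$, and then $\eta=\mu$ gives $i(\mu,\mu')=0$.
\end{proof}

\subsection{Finishing the proof}

We need one more fact, proved in Appendix \ref{app:rigid}.

\begin{lemma}\label{lem:rigid}
A birational automorphism of $\X$ that fixes $h_\gamma$ for every nonseparating curve $\gamma$ belongs to $\Weyl\times\langle\DT\rangle$.
\end{lemma}

\begin{proof}[Proof of Theorem {\upshape\ref{thm:main}}]
Let $\varphi\in\Gamma$. By Theorem \ref{thm:lam}, $\varphi$ acts on $\ML$, permutes the rationally weighted multicurves, and preserves disjointness. A nonzero weighted multicurve has one component exactly when the set of multicurves disjoint from it is maximal under inclusion. So $\varphi$ induces an automorphism of the curve complex. In genus at least two, every such automorphism is induced by a homeomorphism $\psi$ of $\surf$ \cite{Iva}.

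Mutations preserve the greatest common divisor of the coordinates of an integral $\mathcal X$-point. Since $\iota(\gamma_1)$ is primitive, so is $\iota(\gamma)$ for every nonseparating $\gamma$. Hence $\varphi\iota(\gamma)=\iota(\psi\gamma)$ for these curves, and $\varphi=\psi$ on $\ML$ by density. Now $\varphi$ preserves $\omega$, while an orientation-reversing homeomorphism changes the sign of Thurston's form. So $\psi\in\MCG(\surf)$. Replacing $\varphi$ by $\psi^{-1}\varphi$, we may assume that $\varphi$ lies in the kernel $K$ of the action of $\Gamma$ on $\ML$.

Put $y=\varphi y_1$. In the notation of \S\ref{ss:example}, the points $y,\bar y$ are nonzero, integral, and coherent, and
\[
y+\bar y=\mathbf 1_v-\mathbf 1_{v'}+\mathbf 1_u-\mathbf 1_{u'} .
\]
So $y_v,y_u\in\{0,1\}$ and $y_{v'},y_{u'}\in\{0,-1\}$, and the other coordinates of $y$ vanish. Let $p$ be the puncture on the left boundary circle of $\mathbb A_1$, which does not lie on the right one. As $y$ is unweighted, it is orthogonal to $\delta_{p,1}$ and $\delta_{p,n-1}$. This means that $y_v+y_{v'}=y_u+y_{u'}=0$. Therefore $y=y_1$ or $y=\bar y_1$. In either case $H_y=H_{y_1}$, so $\varphi$ fixes $h_{\gamma_1}$.

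This applies to every element of the normal subgroup $K$. Conjugating by mapping classes shows that $\varphi$ fixes $h_\gamma$ for every nonseparating $\gamma$. By Lemma \ref{lem:rigid}, $\varphi\in\Weyl\times\langle\DT\rangle$.

Finally, $\MCG(\surf)$ normalizes $\Weyl$, and $\DT$ is central. The group $\Weyl\times\langle\DT\rangle$ acts faithfully, since a general local system of rank $n\geq3$ is not self-dual. It acts trivially on the unframed local systems coming from Teichm\"uller space, where $\MCG(\surf)$ acts faithfully. This gives the stated decomposition.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:potential}}\label{app:potential}

All cycles in $W_w$ are contractible in $\widehat\surf$. So $J_w$ is graded by homotopy classes of paths, and we may compute in the universal cover of $\widehat\surf$. Since all valences are at least $6$, the lifted triangulation is simplicial, and the two ends of an edge have exactly two common neighbors. We call a path \textit{far} if it visits vertices of two lifted triangles with no common corner.

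\subsection{Paths in $J_0$}
Fix a triangle $t$. A move between non-corner points of $\Theta_n$ is an arrow, unless it runs along a side, in which case we interpret it as an edge step. A word of moves that stays in $\Theta_n$ thus defines an element of $J_0$, which we declare to be zero if the word visits a corner. The edge step in the other direction along a side is a word of two moves in $t$.

The relations $\partial_bW_0$, for $b$ in $t$, say that two consecutive moves may be exchanged whenever both orders stay in $\Theta_n$. A possible move remains possible while other moves are made. It follows that two words with the same starting point and the same number of moves of each kind are equal in $J_0$.

In particular, a word from $\nu$ to the side $\nu_2=0$ contains $\nu_2$ more moves $m_1$ than moves $m_3$. Performing these first, we obtain:
\begin{equation}\tag{$\ast$}\label{eq:one}
\text{a word from $\nu$ to the side $\nu_2=0$ equals $m_1^{\nu_2}$ followed by an edge word.}
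\end{equation}
Here $m_1^{\nu_2}$ is a straight path if $\nu_1>0$, and is zero if $\nu_1=0$. The same holds for the other two sides.

\begin{lemma}\label{lem:normal}
In $J_0$, a path ending on an edge is zero or equal to $\sigma\pi$, where $\sigma$ is straight and $\pi$ is an edge word. If the path is not straight, $\pi$ can be taken nonempty.
\end{lemma}

\begin{proof}
Cut the path at its visits to edges, and induct on the number of pieces. Suppose that $\sigma\pi$ is followed by a piece $\tau$ in the triangle $t$. Apply \eqref{eq:one} to the longest final part of $\sigma\pi\tau$ that is a word in $t$. What precedes this part is a straight path entering $t$ from outside, or is empty. An arrow reaching an edge, followed by an arrow leaving it on the other side, is straight. So the result again has the required form. Its edge word is empty only if the final part was already straight. In that case $\pi$ was empty and the whole path was straight.
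\end{proof}

This proves part (2) of Proposition \ref{prop:potential}.

\begin{lemma}\label{lem:far}
Far paths vanish in $J_w$, for $w=0$ and for very general $w$.
\end{lemma}

\begin{proof}
Let $t_1,t_2$ be lifted triangles with no common corner. Follow a path from $t_1$ until it first reaches a side of $t_2$. If this part is nonzero in $J_0$, it equals $\sigma\pi$. Then $\sigma$ is nontrivial, and the puncture circled by $\sigma$ is a corner of both $t_1$ and $t_2$, which is impossible.

So, for each $N$, the graded piece of $J_w/\m^N$ spanned by the paths from a given vertex of $t_1$ to a given vertex of $t_2$ vanishes at $w=0$. Its vanishing is an open condition on $w$, and there are countably many such conditions.
\end{proof}

\subsection{The central element}
Assume that far paths vanish in $J_w$. Let $p$ be a lifted puncture. Define $Y_p$ to be the straight cycle $C_{p,k}$ based at $v$, at each lifted vertex $v$ with $k\geq1$ tokens at $p$, and to be zero at all other vertices.

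\begin{lemma}\label{lem:Y}
The element $Y_p$ commutes with every lifted arrow.
\end{lemma}

\begin{proof}
This is clear unless the arrow changes the number of tokens at $p$, say between $k$ and $k+1$. If $k\geq1$, the faces between $C_{p,k}$ and $C_{p,k+1}$ form an annulus, crossed by arrows $b_1,b_2,\dots$ of alternating directions. The relation $\partial_{b_{i+1}}W_0$ equates $b_i$ followed by a straight path with a straight path followed by $b_{i+2}$. Applying these relations once around the annulus gives $b_iY_p=Y_pb_i$ in $J_0$.

If $k=0$, the faces form a strip in each triangle at $p$, ending at two corner arrows. One of $b_iY_p$ and $Y_pb_i$ is zero by definition. In the other, the same relations carry $b_i$ to the end of the strip, where the word visits a corner and vanishes.

In $J_w$, each use of a relation $\partial_bW_0$ leaves error terms $\tau\cdot\partial_b(C_{p',k'}^{\,l})\cdot\tau'$. Here $p'$ is the neighbor of $p$ circled by $b$. The paths $\tau$ and $\tau'$ together visit all but at most two of the triangles at $p$, so they visit one, $t_1$, not containing $p'$. The middle factor visits every triangle at $p'$. One of these, $t_2$, contains neither $p$ nor a common neighbor of $p$ and $p'$, since this excludes only four triangles. Then $t_1$ and $t_2$ have no common corner. So all error terms are far, and vanish.
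\end{proof}

For a lifted face $f$, let $k(f,p)$ be the least number of tokens at $p$ among its vertices. Put
\[
t_{p,k}(Y)=\sum_{j=1}^k\ \sum_{l\geq1}l\,w_{p,j,l}\,Y^l,
\]
so that $t_{p,0}=0$. For a vertex $v$ of $f$, consider the following combination of cycles based at $v$:
\[
z_{f,v}=f-\sum_pt_{p,k(f,p)}(Y_p).
\]
Suppose that an arrow $b$ of $C_{p,k}$ separates a positive face $f_+$ from a negative face $f_-$. Then $k(f_+,p)=k-1$ and $k(f_-,p)=k$, while $k(f_+,p')=k(f_-,p')$ for $p'\neq p$. So, at either end $v$ of $b$, the relation $\partial_bW_w=0$ multiplied by $b$ reads $z_{f_+,v}=z_{f_-,v}$.

The faces at a vertex are connected through common arrows. Hence $z_{f,v}$ does not depend on $f$, and these elements descend to the components of an element $z_w\in J_w$. An arrow $b$ commutes with any face containing it, and with each $Y_p$ by Lemma \ref{lem:Y}. So $z_w$ is central, which proves part (3).

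\subsection{Density}
Work modulo $\m^N$, and consider the map sending an automorphism $\theta$ and parameters $w$ to $\theta(W_w)$. It suffices to show that its differential at $(\mathrm{id},0)$ is onto. The image of the differential is spanned by the cycles $C_{p,k}^{\,l}$ and the elements $\tau\,\partial_bW_0$, where $\tau$ is a path parallel to $b$. So we must show that, modulo rotation and the relations of $J_0$, every cycle of positive length is zero or a power of a straight cycle.

First, $z_0$ vanishes at the ends of a corner arrow $b$, since there it equals the product of $b$ and $\partial_bW_0$. Rotating a power of a face moves its base point along an arrow. Thus $z_0^j$, for $j\geq1$, is equivalent to zero at every vertex. Similarly, let $C_{p,k}^{\,l}z_0^j$ be based on an edge, with $j\geq1$ and $k<n-1$. Write $z_0$ as a product of two edge steps and rotate, using Lemma \ref{lem:Y}. The cycle becomes $C_{p,k+1}^{\,l}z_0^j$. For $k=n-1$ it is zero.

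A cycle that meets no edge has equally many moves of each kind, so it is a power of $z_0$. Any other cycle can be based on an edge $e$, and is then zero or $\sigma\pi$, by Lemma \ref{lem:normal}. Suppose that $\sigma$ is trivial or returns to the end of $e$ around which it started. Then $\sigma=C_{p,k}^{\,l}$ with $l\geq0$, and the closed edge word $\pi$ is a power of $z_0$. This case has been settled.

Otherwise, $\sigma$ arrives around the other end of $e$. Its first and last crossings of a triangle then lie on the same side of $e$. They are different crossings, because no triangle has two sides identified. After rotation, the cycle contains the last crossing, then $\pi$, then the first crossing. In suitable coordinates this is a word in one triangle from the side $\nu_1=0$, through the side $\nu_3=0$, to the side $\nu_2=0$. It vanishes by \eqref{eq:one}. This proves part (1). \qed

\section{Proof of Lemma \ref{lem:rigid}}\label{app:rigid}

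The idea of twisting along three disjoint curves is taken from \cite{BCL}. Let $\varphi$ be the automorphism, and let $x\in\X$ be very general. Let $\rho,\rho':\pi_1(\surf)\to\mathrm{SL}_n(\CC)$ lift the monodromies of $x$ and $\varphi(x)$. It suffices to show that $\rho'$ is projectively conjugate to $\rho$ or to its dual. Indeed, $\varphi(x)$ then lies in the orbit of $x$ under the finite group $\Weyl\times\langle\DT\rangle$, so $\varphi$ agrees with one element of this group on a Zariski dense set.

A \textit{comb} consists of a curve $\beta$ and three distinct disjoint curves $\alpha_1,\alpha_2,\alpha_3$, each meeting $\beta$ once. Since $x$ is very general, each $\rho(\alpha_j)$ is diagonalizable, and the ratios of its eigenvalues generate a free abelian group of rank $n-1$. Let $A,B,C$ be the matrices of parallel transport along the three arcs of $\beta$, in eigenbases for the $\alpha_j$. None of their entries vanishes, since this is so for the $(n-1)$-th symmetric power of a Fuchsian representation. For diagonal matrices $D_1,D_2,D_3$, put
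\[
G=\Tr(D_1AD_2BD_3C),\qquad G^\vee=\Tr\big((D_1AD_2BD_3C)^{-1}\big).
\]
These are irreducible Laurent polynomials in the entries of the $D_j$, because a factorization of a trilinear form of this shape would force $A$, $B$, or $C$ to have rank one. Define $A',B',C',G',G'^\vee$ likewise for $\rho'$.

Twisting $\beta$ along the $\alpha_j$ produces nonseparating curves. So $GG^\vee$ at $D_j=\rho(\alpha_j)^{k_j}$ equals $G'G'^\vee$ at $D_j=\rho'(\alpha_j)^{k_j}$, for all $k_j\in\ZZ$. Each product of three nontrivial ratios of entries, one from each $D_j$, occurs in $GG^\vee$ with a nonzero coefficient. By linear independence of exponentials, $\rho(\alpha_j)$ and $\rho'(\alpha_j)$ have the same ratios of eigenvalues. The matching of these ratios is an automorphism of the root system $A_{n-1}$. After reordering the eigenbases, the two diagonal matrices are therefore projectively equal or inverse to each other. By Zariski density,
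\[
(GG^\vee)(D_1,D_2,D_3)=(G'G'^\vee)(D_1^{\pm1},D_2^{\pm1},D_3^{\pm1})
\]
for some choice of signs.

Now use unique factorization. The Newton polytope of $G$ is a product of three $(n-1)$-simplices, and that of $G^\vee$ is its negative. As $n\geq3$, a simplex is not a translate of its negative, so the three signs agree. Dualizing $\rho'$ if necessary, we may take them positive, and then $G'$ is a constant multiple of $G$. That is,
\[
\frac{A'_{ij}}{A_{ij}}\cdot\frac{B'_{jk}}{B_{jk}}\cdot\frac{C'_{ki}}{C_{ki}}\quad\text{is independent of }i,j,k.
\]
Hence the matrix $(A'_{ij}/A_{ij})$ has rank one, and we can rescale the first two eigenbases so that $A'=A$. Then $B'_{jk}/B_{jk}$ depends only on $k$, and we can rescale the third so that $B'=B$. Finally $C'$ is a multiple of $C$. Thus there is $\theta\in\mathrm{Aut}(\mathrm{PGL}_n(\CC))$ such that $\rho'=\theta\circ\rho$, projectively, on the fundamental group of the comb.

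Fix $\beta$ and $\alpha_1$, and take their intersection as base point. They generate a subgroup with Zariski dense image under $\rho$, so $\theta$ is the same for all combs containing them. The surface cut along $\beta\cup\alpha_1$ has a fundamental group generated by simple loops. Hence $\pi_1(\surf)$ is generated by $\beta$, $\alpha_1$, and the curves $\alpha_2\neq\alpha_1$ that are disjoint from $\alpha_1$ and meet $\beta$ once, based along $\beta$.

Each such $\alpha_2$ belongs to a comb with $\beta$ and $\alpha_1$. To obtain $\alpha_3$, slide a copy of $\alpha_2$ across a puncture in the cut surface. The result can be isotopic to $\alpha_1$ only if $\alpha_1$ and $\alpha_2$ bound an annulus containing just that puncture. As $g\geq2$, this excludes at most one of the $s\geq2$ punctures. Therefore $\rho'=\theta\circ\rho$ on all of $\pi_1(\surf)$. \qed

\end{document}
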